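\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Tangent maps at Oseen--Frank defects]{Tangent maps at Oseen--Frank point defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No monotonicity formula is known for minimizers of the Oseen--Frank energy, and their point defects have been classified only when the three elastic constants coincide. We classify them for all constants sufficiently close to one another. Every defect has a unique tangent map, which is homogeneous and axially symmetric. If the splay and twist constants differ, there are exactly three such maps up to symmetry: a radial one, a hyperbolic one, and a twisted one whose angle is close to $\arccos(-1/4)$. If these two constants agree, there is a one-parameter family, which we construct for every value of the bend constant.
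\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be open and let $k_1,k_2,k_3>0$. The Oseen--Frank energy of a director field $u\in W^{1,2}(\Omega,S^2)$ is the integral of
\[
k_1(\Div u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2+(k_2+k_4)\big(\tr(\nabla u)^2-(\Div u)^2\big).
\]
The first three terms measure splay, twist and bend. The last is a null Lagrangian, so minimizers do not depend on $k_4$. Taking $k_4=0$ and dividing by $k_2$, we obtain
\begin{equation}\label{energy}
E_\ka(u)=\int_\Omega W_\ka\,dx,\qquad W_\ka=|\nabla u|^2+\al(\Div u)^2+\be\,|(u\cdot\nabla)u|^2,
\end{equation}
where
\[
\ka=(\al,\be)=\Big(\frac{k_1-k_2}{k_2},\frac{k_3-k_2}{k_2}\Big),\qquad |\ka|:=|\al|+|\be|.
\]
A \emph{minimizer} is a map which minimizes $E_\ka$, for its own boundary values, on every ball compactly contained in $\Omega$. A map is \emph{homogeneous} if it depends only on $\om:=x/|x|$.

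When $\ka=0$, minimizers are harmonic maps. By the work of Schoen and Uhlenbeck \cite{SU} and Simon \cite{Si}, their singular points are isolated and each has a unique homogeneous blow-up, called the tangent map. Brezis, Coron and Lieb found all the possibilities.

\begin{theorem}[\cite{BCL}]\label{t:BCL}
The nonconstant homogeneous minimizers of $E_0$ on $\R^3$ are the maps $R\om$, $R\in O(3)$. Each is the only minimizer in $B_1$ with its boundary values.
\end{theorem}

This theory rests on the monotonicity formula, which is not available when $\ka\neq0$. The structure of the defects in that case is a long-standing problem; see \cite{Ha,Ba} for background. Hardt, Kinderlehrer and Lin \cite{HKL1,HKL2} proved that the singular set has dimension less than one. Almgren and Lieb \cite{AL} observed that singular points remain isolated when $|\ka|$ is small. Boundary regularity for arbitrary constants is studied in \cite{DFWW}.

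Much of the remaining work concerns the radial hedgehog $x/|x|$. It is a minimizer if $k_1\leqslant k_2$ by Lin \cite{Lin}, and it is stable exactly when $8(k_1-k_2)\leqslant k_3$ \cite{He,CT}. Bousquet and Lamy \cite{BL} recently proved that it is a minimizer when $|\ka|$ is small. Radial and hyperbolic defects are compared in the physics literature by means of trial configurations \cite{LT}. To our knowledge, there is no $\ka\ne0$ for which it was known that blow-ups at a general defect are homogeneous, or unique, or what they are. We answer these three questions for all small $\ka$.

\begin{theorem}\label{t:main}
There exists $\ep>0$ with the following property. If $|\ka|\leqslant\ep$ and $x_0$ is a singular point of a minimizer $u$ of $E_\ka$, then, as $r\downarrow0$, the maps $u(x_0+r\,\cdot)$ converge in $C^2_{loc}(\R^3\setminus\{0\})$ and in $W^{1,2}_{loc}(\R^3)$ to a homogeneous, axially symmetric minimizer.
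\end{theorem}

The energy is invariant under $u\mapsto-u$ and under the action
\[
(Q\star u)(x):=Qu(Q^{-1}x),\qquad Q\in O(3).
\]
Two maps are \emph{equivalent} if they are related by these symmetries. Axial symmetry means that $Q\star u=u$ for all rotations $Q$ about some axis. We write $R_e(\theta)$ for the rotation through the angle $\theta$ about the unit vector $e$, and we put
\[
\theta_*:=\arccos(-1/4)\approx104.5^\circ.
\]

\begin{theorem}\label{t:class}
If $\ep$ is small enough and $|\ka|\leqslant\ep$, the nonconstant homogeneous minimizers of $E_\ka$ on $\R^3$ are, up to equivalence, exactly the following.
\begin{enumerate}
\item[(i)] If $k_1\neq k_2$, there are three: the radial defect $\om$, a hyperbolic defect $U^{h}$ and a twisted defect $U^{t}$. They satisfy
\[
\|U^{h}-R_e(\pi)\om\|_{C^2(S^2)}+\|U^{t}-R_e(\theta_*)\om\|_{C^2(S^2)}\leqslant C|\ka|.
\]
\item[(ii)] If $k_1=k_2$, they are the maps $V_\theta$ of Theorem \ref{t:equal}.
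\end{enumerate}
Each is the only minimizer in $B_1$ with its boundary values.
\end{theorem}

Thus most of the maps in Theorem \ref{t:BCL} are not limits of Oseen--Frank tangent maps with $k_1\ne k_2$. Only the angles $0$, $\theta_*$ and $\pi$ survive, however $\ka$ tends to zero. Proposition \ref{p:select} shows which type is selected by rotated boundary data: the twisted one if $k_1>k_2$, and one of the other two if $k_1<k_2$. The next result needs no smallness assumption.

\begin{theorem}\label{t:equal}
Let $k_1=k_2$ and let $k_3>0$ be arbitrary. There is a continuous family $V_\theta$, $0\leqslant\theta\leqslant\pi$, of pairwise inequivalent, homogeneous, axially symmetric minimizers of degree one, with $V_0=\om$.
\end{theorem}

\begin{remark}
The number $\ep$ comes from a compactness argument and is not explicit. For constants far from one another, we prove neither the existence of tangent maps nor the finiteness of the singular set.
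\end{remark}

Our method is adapted from the work of Lamm, Malchiodi and Micallef on $\al$-harmonic maps \cite{LMM}. They treat a perturbation which destroys a group of symmetries in three steps: they show that solutions are close to the group, choose the group element optimally so that the remainder is controlled by the symmetry-breaking term, and differentiate along the group to see which elements survive. Here the broken symmetry is the rotation of the target alone. The optimal rotation now depends on the distance to the defect, and the derivative along the group determines how it drifts. The drift takes place essentially in one variable, the angle of the rotation, and this replaces the monotonicity formula.

The paper is organized as follows. Section \ref{s:group} contains the equations and their linearization. In Section \ref{s:close} we show that a minimizer is close to some rotation at every small scale around a defect. In Section \ref{s:equal} we prove Theorem \ref{t:equal} by a calibration which extends those of Lin \cite{Lin} and of Coron and Gulliver \cite{CG}. We compute the derivative along the group in Section \ref{s:torque}. In Section \ref{s:opt} we improve the closeness, by a blow-up to Jacobi fields of the kind introduced by Allard and Almgren \cite{AA}. Theorems \ref{t:main} and \ref{t:class} are proved in Sections \ref{s:pf} and \ref{s:min}.

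\section{The Action of the Rotation Group}\label{s:group}

Except in Section \ref{s:equal}, we assume that $|\ka|\leqslant\frac14$. Since $(\Div u)^2\leqslant2|\nabla u|^2$, we then have $|W_\ka-|\nabla u|^2|\leqslant2|\ka||\nabla u|^2\leqslant\frac12|\nabla u|^2$.

\subsection{The equations}
Where it is smooth, a minimizer satisfies $\cT_\ka(u)=0$, where
\[
\cT_\ka(u):=|x|^2\Big(\Delta u+|\nabla u|^2u+(I-u\otimes u)\big(\al\nabla\Div u+\be B(u)\big)\Big)
\]
and $B(u):=\sum_j\partial_j\big(u^j(u\cdot\nabla)u\big)-(\nabla u)^T(u\cdot\nabla)u$. For any smooth sphere-valued map, $\cT_\ka(u)$ is orthogonal to $u$.

Variations of the domain show that the stress tensor
\[
S_{ij}=W_\ka\delta_{ij}-\partial_iu\cdot\frac{\partial W_\ka}{\partial(\partial_ju)}
\]
of a minimizer is divergence free in the sense of distributions, also across singular points. Testing with a radial function times a constant vector, we find that the force
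\begin{equation}\label{force}
\cP_\ka(u):=\int_{\partial B_r}S\om\,dA
\end{equation}
vanishes on every sphere near which $u$ is smooth. For homogeneous maps and $\ka=0$, this is the centre of mass condition of \cite{BCL}.

We use the variables $t=\log|x|$ and $\om\in S^2$. In these variables $\cT_\ka$ and $\cP_\ka$ are autonomous and affine in $\ka$. With $\nabla$ and $\Delta$ now taken on $S^2$,
\begin{align*}
\cT_0(u)&=u_{tt}+u_t+\Delta u+(|u_t|^2+|\nabla u|^2)u,\\
\cP_0(u)&=\int_{S^2}\big((|\nabla u|^2-|u_t|^2)\,\om-2(\nabla u)^Tu_t\big)\,dA.
\end{align*}

\subsection{Jacobi fields}
Let $R\in SO(3)$ and let $w(t,\cdot)$ be a tangent vector field on $S^2$. The derivatives of $\cT_0$ and $\cP_0$ at $R\om$ in the direction $Rw$ are
\begin{equation}\label{lin}
R(w_{tt}+w_t-Jw)\qquad\text{and}\qquad-2\int_{S^2}(w_t+w)\,dA.
\end{equation}
For the second formula we used $\int(\Div w)\,\om=-\int w$. Here $Jw=-(\Delta w)^\top-2w$ is the Jacobi operator of the identity of $S^2$.

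The eigenvalues of $J$ are $l(l+1)-2$ for $l\geqslant1$; see \cite{Sm} or \cite[Section 6]{LMM}. Its kernel is the tangent space of the M\"obius group. It is spanned by the rotations $\zeta\times\om$, which are odd in $\om$, and the dilations $q^\top:=q-(q\cdot\om)\om$, which are even. Note that
\begin{equation}\label{killing}
\int_{S^2}\om\times(\zeta\times\om)\,dA=\frac{8\pi}{3}\,\zeta .
\end{equation}

\begin{lemma}\label{l:jacobi}
Suppose that $|w|\leqslant Ce^{|t|/2}$ and that, for some $\zeta\in\R^3$,
\begin{equation}\label{jacobi}
w_{tt}+w_t-Jw=\zeta\times\om,\qquad\int_{S^2}(w_t+w)\,dA=0.
\end{equation}
\begin{enumerate}
\item[(a)] If $w$ is defined for all $t\in\R$, then $w=(t\zeta+\zeta_0)\times\om$ for some $\zeta_0\in\R^3$.
\item[(b)] If $w$ is defined for $t\leqslant0$, $\zeta=0$, and $w(0,\cdot)=q^\top$ for some $q\in\R^3$, then $w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
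After subtracting $t\zeta\times\om$ we may assume that $\zeta=0$. Expand $w$ in eigenfields of $J$. The dilation component is determined by $\int w\,dA$. By the second equation it is a multiple of $e^{-t}$, so it vanishes by the growth bound. The rotation component is a combination of $1$ and $e^{-t}$, so it is constant.

Every other component is a combination of $e^{\gamma_\pm t}$, where $\gamma_\pm^2+\gamma_\pm\geqslant4$, so that $\gamma_+>1$ and $\gamma_-<-2$. In case (a) both terms are excluded by the growth bound. In case (b) the term $e^{\gamma_-t}$ is excluded by the growth bound, and then the boundary condition removes $e^{\gamma_+t}$ and the rotation component.
\end{proof}

\begin{lemma}\label{l:linear}
Let $\ka_j\to0$. Let $u_j,\tilde u_j$ be sphere-valued maps, defined on domains exhausting $\R\times S^2$, which both converge to $R\om$ in $C^3_{loc}$. Suppose that
\[
\cT_{\ka_j}(u_j)=0,\qquad\cT_{\ka_j}(\tilde u_j)=-\xi_j\times\tilde u_j,\qquad\cP_{\ka_j}(u_j)=\cP_{\ka_j}(\tilde u_j)=0,
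\]
where $\xi_j\in\R^3$. Suppose also that $|u_j-\tilde u_j|\leqslant CN_je^{|t|/2}$ and $\xi_j/N_j\to R\zeta$ for some $N_j>0$. Then a subsequence of $(u_j-\tilde u_j)/N_j$ converges in $C^2_{loc}$ to $R\big((t\zeta+\zeta_0)\times\om\big)$ for some $\zeta_0\in\R^3$.
\end{lemma}

\begin{proof}
The operator $\cT_\ka(u)$ is a polynomial in $u$ and its first two derivatives. Hence $(u_j-\tilde u_j)/N_j$ solves a linear system with right hand side $\xi_j\times\tilde u_j/N_j$. The coefficients converge in $C^1_{loc}$ to those of the linearization of $\cT_0$ at $R\om$, whose principal part is the Laplacian. By the Schauder estimates, a subsequence converges in $C^2_{loc}$ to a limit $Rw$.

Since $(u_j+\tilde u_j)\cdot(u_j-\tilde u_j)=0$, the field $w$ is tangent to $S^2$. By \eqref{lin} it satisfies \eqref{jacobi}, and Lemma \ref{l:jacobi}(a) applies.
\end{proof}

\section{Closeness to the Rotation Group}\label{s:close}

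We use the following facts from \cite{HKL1,HKL2}; see also \cite{Lu}. Their proofs depend only on bounds for the integrand and its ellipticity, so the constants are uniform for $|\ka|\leqslant\frac14$.
\begin{enumerate}
\item[(F1)] A minimizer in $B_{2r}$ satisfies $\int_{B_r}|\nabla u|^2\leqslant Cr$.
\item[(F2)] If $\ka_j\to\ka$ and $u_j$ are minimizers of $E_{\ka_j}$, then a subsequence converges strongly in $W^{1,2}_{loc}$ to a minimizer of $E_\ka$.
\item[(F3)] If $r^{-1}\int_{B_r}|\nabla u|^2$ is small enough, then the minimizer $u$ is smooth in $B_{r/2}$, with scale-invariant bounds on all derivatives. The same holds at the boundary, at small scales, for smooth domains and boundary data.
\end{enumerate}
In particular, the convergence in (F2) is smooth away from the singular set of the limit, and a limit of singular points is singular.

Put $Z_s:=[s-1,s+1]\times S^2$. A smooth map $u\colon(-\infty,1]\times S^2\to S^2$ is \emph{$\delta$-close to $SO(3)$} if for every $s\leqslant0$ there is $R\in SO(3)$ with $\|u-R\om\|_{C^3(Z_s)}\leqslant\delta$. The rotation may depend on $s$.

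\begin{proposition}\label{p:close}
For every small $\delta>0$ there exist $\ep>0$ and $\rho\in(0,\frac13)$ with the following property. If $|\ka|\leqslant\ep$ and $u$ is a minimizer in $B_1$ which is singular at $0$, then $u$ is smooth in $B_{3\rho}\setminus\{0\}$, and one of the maps $\pm u(\rho e^t\om)$ is $\delta$-close to $SO(3)$.
\end{proposition}

\begin{proof}
Let $\ka_j\to0$ and $r_j\to0$, and let $u_j$ be minimizers of $E_{\ka_j}$ in $B_1$ which are singular at $0$. A subsequence of $u_j(r_j\,\cdot)$ converges to a minimizer $u$ of $E_0$ on $\R^3$ which is singular at $0$.

The ratio $r^{-1}\int_{B_r}|\nabla u|^2$ is nondecreasing, and it is bounded by (F1). The tangent maps of $u$ at $0$ and at infinity are therefore nonconstant homogeneous minimizers. By Theorem \ref{t:BCL} the ratio tends to $8\pi$ at both ends. So it is constant, $u$ is homogeneous, and $u=R\om$ with $R\in O(3)$. By (F3) the convergence is smooth on $\{\frac13\leqslant|x|\leqslant3\}$.

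Arguing by contradiction, we obtain the proposition with $O(3)$ in place of $SO(3)$. For small $\delta$, the sign of $\det R$ does not depend on $s$.
\end{proof}

For harmonic maps, the next lemma is part of the stability theorem of Hardt and Lin \cite{HL}.

\begin{lemma}\label{l:one}
Let $\ka_j\to0$, let $h_j\colon S^2\to S^2$ converge smoothly to $R\om$, where $R\in SO(3)$, and let $u_j$ minimize $E_{\ka_j}$ in $B_1$ with boundary values $h_j$. Then $u_j\to R\om$ smoothly on compact subsets of $\overline{B_1}\setminus\{0\}$. For large $j$, the map $u_j$ has exactly one singular point $p_j$, and $p_j\to0$.
\end{lemma}

\begin{proof}
Comparison with the homogeneous extension of $h_j$ gives $E_0(u_j)\leqslant8\pi+o(1)$. By Theorem \ref{t:BCL} and lower semicontinuity, $u_j\to R\om$ strongly in $W^{1,2}(B_1)$. By (F3) the convergence is smooth away from $0$. Since $h_j$ has degree one, $u_j$ has a singular point $p_j$, and all its singular points tend to $0$. Proposition \ref{p:close}, applied in $B_{1/2}(p_j)$, shows that there is only one.
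\end{proof}

\section{Minimizers with Equal Splay and Twist Constants}\label{s:equal}

In this section $\al=0$ and $\be>-1$ is arbitrary. For $y\in S^2$ let
\[
A(y):=(I+\be\,y\otimes y)^{1/2}.
\]
Given a map $u$, choose at each point an oriented orthonormal basis $f_1,f_2$ of $T_uS^2$, and put $g_i:=(\nabla u)^Tf_i$. The vector $D(u):=g_1\times g_2$ does not depend on this choice. Writing $A=A(u)$, we have
\begin{equation}\label{calib}
W_\ka=|Ag_1|^2+|Ag_2|^2\geqslant2|Ag_1\times Ag_2|=2\sqrt{1+\be}\;|A^{-1}D(u)|.
\end{equation}
Equality holds if and only if
\begin{equation}\label{conf}
|Ag_1|=|Ag_2|,\qquad Ag_1\cdot Ag_2=0.
\end{equation}

\begin{lemma}\label{l:calib}
Let $V\colon S^2\to S^2$ be an odd, orientation preserving, bi-Lipschitz homeomorphism whose homogeneous extension satisfies \eqref{conf} almost everywhere. Then this extension is a minimizer of $E_\ka$.
\end{lemma}

\begin{proof}
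Let $\ell\colon S^2\to\R^3$ be smooth and odd. Each component $\ell_i$ has mean zero, so $\ell_i\,dA=d\lambda_i$ for a one-form $\lambda_i$ on $S^2$. Extend $\lambda_i$ to a compactly supported form on $\R^3$. For every ball $B$ and every $u\in W^{1,2}(B,S^2)$,
\[
\int_B\ell(u)\cdot D(u)\,dx=\sum_i\int_Bdx^i\wedge u^*(d\lambda_i).
\]
The right hand side is continuous on $W^{1,2}(B,\R^3)$. By Stokes' theorem and density, it depends only on the trace of $u$. By uniform approximation, the left hand side depends only on the trace for every continuous odd $\ell$.

Now take
\[
\ell(y):=\frac{A(y)^{-2}V^{-1}(y)}{|A(y)^{-1}V^{-1}(y)|}.
\]
This map is continuous and odd, and $|A\ell|=1$. By \eqref{calib}, every map $u$ satisfies $W_\ka\geqslant2\sqrt{1+\be}\,\ell(u)\cdot D(u)$. For $u=V$, the vector $D(V)$ is a positive multiple of $\om=V^{-1}(V(\om))$, and \eqref{conf} holds. So equality holds for $V$, and the lemma follows by integration.
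\end{proof}

\begin{proof}[Proof of Theorem \ref{t:equal}]
Let $(\vartheta,\varphi)$ be spherical coordinates with pole $e=(0,0,1)$, and let $e_\vartheta,e_\varphi$ be the corresponding unit vectors. We look for
\[
V=\big(\sin\chi\cos(\varphi+\psi),\ \sin\chi\sin(\varphi+\psi),\ \cos\chi\big),\qquad\chi=\chi(\vartheta),\quad\psi=\psi(\vartheta).
\]
On the unit sphere, in the coordinate frame of the target,
\[
g_1=\chi'e_\vartheta,\qquad g_2=\psi'\sin\chi\,e_\vartheta+\frac{\sin\chi}{\sin\vartheta}\,e_\varphi.
\]
Put
\[
a:=V\cdot e_\vartheta=\sin\chi\cos\psi\cos\vartheta-\cos\chi\sin\vartheta,\qquad b:=V\cdot e_\varphi=\sin\chi\sin\psi,
\]
and introduce $\sigma=\log\tan(\vartheta/2)$ and $\mu=\log\tan(\chi/2)$. Since
\[
Ag_i\cdot Ag_k=g_i\cdot g_k+\be(V\cdot g_i)(V\cdot g_k),
\]
the conditions \eqref{conf} are satisfied if
\begin{equation}\label{ode}
\frac{d\mu}{d\sigma}=\frac{\sqrt{1+\be(a^2+b^2)}}{1+\be a^2},\qquad\frac{d\psi}{d\sigma}=-\frac{\be ab}{1+\be a^2}.
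\end{equation}

For $\theta\in\R$, solve \eqref{ode} with $\mu(0)=0$ and $\psi(0)=\theta$. As $a^2+b^2\leqslant1$, both right hand sides are bounded, and the first has a positive lower bound. Hence the solution exists for all $\sigma$, and $|\mu|\geqslant c|\sigma|$. Since $\sin\vartheta=1/\cosh\sigma$ and $\sin\chi=1/\cosh\mu$, it follows that $|a|+|b|\leqslant Ce^{-c|\sigma|}$. Inserting this in \eqref{ode} gives
\begin{equation}\label{odeest}
|\mu-\sigma|+|\psi-\theta|\leqslant C|\be|,
\end{equation}
with $C$ locally uniform in $\be>-1$.

In particular $\sin\chi/\sin\vartheta$ is bounded above and below. The resulting map $V_\theta$ is therefore an orientation preserving bi-Lipschitz homeomorphism of $S^2$, and it depends continuously on $\theta$. The system is invariant under $(\sigma,\mu,\psi)\mapsto(-\sigma,-\mu,\psi)$, so $V_\theta$ is odd. By Lemma \ref{l:calib} it is a minimizer. It is smooth away from the origin by (F3), which holds for all positive elastic constants \cite{HKL1}. Clearly $V_0=\om$, $V_{\theta+2\pi}=V_\theta$, and $V_{-\theta}$ is a mirror image of $V_\theta$.

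Finally, suppose that $V_\theta$ and $V_{\theta'}$ are equivalent, with $\theta,\theta'\in[0,\pi]$. Both have degree one, so $V_{\theta'}=Q\star V_\theta$ for some $Q\in O(3)$. On the equator we have $\om\cdot V_\theta=\cos\theta$. If $Qe=\pm e$, this gives $\theta=\theta'$. Otherwise $V_{\theta'}$ has two axes of symmetry and is invariant under $SO(3)$. Then both maps equal $\om$, and $\theta=\theta'=0$.
\end{proof}

\section{The Derivative along the Group}\label{s:torque}

A map $u\colon S^2\to S^2$ which is uniformly close to a rotation has a unique nearest rotation $R$ in $L^2$, and $R$ depends smoothly on $u$. We call it the \emph{optimal rotation} of $u$. Among nearby rotations it is characterized by
\begin{equation}\label{orth}
\int_{S^2}u\times R\om\,dA=0.
\end{equation}
The optimal rotation of $Q\star u$ is $QRQ^{-1}$.

\begin{lemma}\label{l:LS}
For $|\ka|$ small and $R\in SO(3)$, there are a smooth odd map $U_R\colon S^2\to S^2$ with optimal rotation $R$ and a vector $\xi(R)\in\R^3$ such that
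\begin{equation}\label{LS}
\cT_\ka(U_R)=-\xi(R)\times U_R,\qquad\cP_\ka(U_R)=0.
\end{equation}
The pair $(U_R,\xi(R))$ is unique in a $C^4\times\R^3$ neighbourhood of $(R\om,0)$ of fixed size. It depends smoothly on $(R,\ka)$, and $\|U_R-R\om\|_{C^m}+|\xi(R)|\leqslant C_m|\ka|$ for every $m$.

Moreover, $U_{R_e(\theta)}$ is symmetric about the axis $e$, $U_I=\om$, and
\[
\xi(R_e(\theta))=F(\theta,\ka)\,e
\]
for a smooth function $F$ which is odd and $2\pi$-periodic in $\theta$.
\end{lemma}

\begin{proof}
Write $U=R(\sqrt{1-|v|^2}\,\om+v)$, where $v$ is a small odd tangent field of class $C^{3,1/2}$. Condition \eqref{orth} says that $v$ is orthogonal in $L^2$ to the fields $\zeta\times\om$. The vector $\cT_\ka(U)+\xi\times U$ is odd and orthogonal to $U$. It therefore vanishes if and only if the tangential part of $R^{-1}(\cT_\ka(U)+\xi\times U)$ does.

At $\ka=0$, $v=0$, $\xi=0$, the derivative of this tangential part is
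\[
(v,\xi)\mapsto-Jv+(R^{-1}\xi)\times\om.
\]
The odd part of $\ker J$ consists of the fields $\zeta\times\om$, so this is an isomorphism onto the odd tangent fields of class $C^{1,1/2}$. The implicit function theorem applies uniformly in $R$, and elliptic regularity gives the higher estimates. The force vanishes because $(-I)\star U_R=U_R$, while $-I$ reverses the vector \eqref{force}.

By uniqueness, $U_{QRQ^{-1}}=Q\star U_R$ and $\xi(QRQ^{-1})=Q\xi(R)$ for $Q\in SO(3)$. The remaining assertions follow by letting $Q$ commute with $R$, and from $R_e(-\theta)=R_{-e}(\theta)$.
\end{proof}

\begin{proposition}\label{p:F}
There is a smooth function $G$ such that
\begin{equation}\label{F}
F(\theta,\ka)=\al\,\sin\theta\;G(\theta,\ka),\qquad G(\theta,0)=-\tfrac25(1+4\cos\theta).
\end{equation}
If $\al=0$, then the maps $U_{R_e(\theta)}$, $\theta\in\R$, are exactly the maps $V_\theta$, $\theta\in\R$.

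If $\al\ne0$ and $|\ka|$ is small, the zeros of $F$ in $[0,\pi]$ are $0$, $\pi$ and one angle $\theta_\ka=\theta_*+O(|\ka|)$. The function $\al F$ is negative on $(0,\theta_\ka)$ and positive on $(\theta_\ka,\pi)$.
\end{proposition}

\begin{proof}
First let $\al=0$. The maps $V_\theta$ are uniformly Lipschitz on $S^2$, so by (F3) they are bounded in every $C^m$. By \eqref{odeest} and interpolation, $V_\theta\to R_e(\theta)\om$ in $C^4$ as $\be\to0$, uniformly in $\theta$.

The optimal rotation of $V_\theta$ commutes with all rotations about $e$. Hence it equals $R_e(\hat\theta)$, where $\hat\theta$ is close to $\theta$ and depends continuously on it. In particular $\hat\theta$ takes all real values. Since $V_\theta$ is odd and $\cT_\ka(V_\theta)=0$, the uniqueness in Lemma \ref{l:LS} gives $V_\theta=U_{R_e(\hat\theta)}$ and $F(\hat\theta,\ka)=0$. Thus $F$ vanishes identically when $\al=0$. It also vanishes when $\sin\theta=0$, because it is odd and periodic. This proves the factorization in \eqref{F}.

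To find $G(\theta,0)$, take $\be=0$ and pair \eqref{LS} with $e\times U$, where $U=U_R$ and $R=R_e(\theta)$. This is the derivative of $U$ along the broken symmetry. The Dirichlet energy is invariant under rotations of the target, and accordingly $\int_{S^2}\cT_0(U)\cdot(e\times U)=0$. We are left with
\begin{equation}\label{pair}
F\int_{S^2}|e\times U|^2\,dA=-\al\int_{S^2}\nabla\Div U\cdot(e\times U)\,dA,
\end{equation}
where the derivatives are those of the homogeneous extension to $\R^3$.

We evaluate both integrals at $U=R\om$. Put $z=\om\cdot e$ and $c=\cos\theta$. Then
\[
\Div(R\om)=\frac{\tr R-\om\cdot R\om}{|x|}=\frac{d(z)}{|x|},\qquad d(z):=1+c-(1-c)z^2.
\]
On the unit sphere the gradient of this function is $-(d+zd')\om+d'e$. The vector $e\times R\om$ is orthogonal to $e$, has squared length $1-z^2$, and satisfies $\om\cdot(e\times R\om)=-(1-z^2)\sin\theta$. Hence
\[
\nabla\Div(R\om)\cdot(e\times R\om)=\big(1+c-3(1-c)z^2\big)(1-z^2)\sin\theta.
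\]
The averages of $1-z^2$ and $z^2(1-z^2)$ over $S^2$ are $\frac23$ and $\frac2{15}$. So the last expression has average $\frac4{15}(1+4c)\sin\theta$, and \eqref{pair} yields
\[
\partial_\al F(\theta,0)=-\tfrac25(1+4c)\sin\theta.
\]
This proves \eqref{F}. The final assertions hold because $\theta_*$ is the only zero of $G(\cdot,0)$ in $[0,\pi]$ and this zero is simple.
\end{proof}

\begin{remark}
The angle $\theta_*$ is not a critical point of the energy of $R_e(\theta)\om$ in the unit ball. The average of $d^2$ is $\frac1{15}(8+24c+28c^2)$, which is critical at $c=-\frac37$. The two conditions differ because rotating the target also changes the boundary values.
\end{remark}

\section{Optimal Rotation and Better Closeness}\label{s:opt}

Let $u$ be $\delta$-close to $SO(3)$, with $\delta$ small, and let $R(s)$ be the optimal rotation of $u(s,\cdot)$. Define the angular velocity $\Lambda(s)\in\R^3$ by $\dot R\,\om=\Lambda\times R\om$. The next proposition bounds the distance from $u$ to $U_{R(s)}$ in terms of $\xi(R(s))$ rather than $|\ka|$. This is essential, since $\xi$ can be much smaller than $|\ka|$.

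\begin{proposition}\label{p:better}
For every $\eta>0$ there exists $\delta>0$ with the following property. Suppose that $|\ka|\leqslant\delta$, that $u$ is $\delta$-close to $SO(3)$, and that $\cT_\ka(u)=0$ and $\cP_\ka(u)=0$. Then for every $s\leqslant0$, with $U=U_{R(s)}$ and $\xi=\xi(R(s))$,
\begin{equation}\label{better}
\|u-U-(t-s)\,\xi\times U\|_{C^2(Z_s)}\leqslant\eta\,\big(|\xi|+e^{s/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that \eqref{better} fails for $u_j$, $\ka_j$, $s_j$, with $\delta_j\to0$. Denote the corresponding objects by $R_j$, $U_j$, $\xi_j$, and put $N_j:=|\xi_j|+e^{s_j/2}$. The left hand side of \eqref{better} is $O(\delta_j)$, so $s_j\to-\infty$. Both $u_j(s_j,\cdot)$ and $U_j$ have optimal rotation $R_j$, so
\begin{equation}\label{orth2}
\int_{S^2}\big(u_j(s_j,\cdot)-U_j\big)\times R_j\om\,dA=0.
\end{equation}
Set
\[
d_j(t):=\max_{S^2}|u_j(t,\cdot)-U_j|,\qquad m_j:=\max_{t\leqslant0}e^{-|t-s_j|/2}d_j(t).
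\]
Since $d_j\leqslant2$, the second maximum is attained at some $t_j$.

We claim that $m_j=O(N_j)$. If not, we may assume that $m_j/N_j\to\infty$. As $m_j\leqslant2e^{(s_j-t_j)/2}\leqslant2N_je^{-t_j/2}$, we have $t_j\to-\infty$. The choice of $t_j$ gives
\[
d_j(t_j+t)\leqslant e^{|t|/2}d_j(t_j)\qquad\text{for }t\leqslant-t_j.
\]
After passing to a subsequence, one of the following holds for all $j$.
\begin{enumerate}
\item[(i)] $|t_j-s_j|<1$.
\item[(ii)] $|t_j-s_j|\geqslant1$. In this case $d_j(t_j')\leqslant e^{-1/2}d_j(t_j)$, where $t_j'$ is the point at distance one from $t_j$ in the direction of $s_j$.
\end{enumerate}
We have $d_j(s_j)=O(\delta_j)$, and $d_j$ varies by $O(\delta_j)$ on unit intervals. So in both cases $d_j(t_j)=O(\delta_j)$. Consequently, along a further subsequence, $u_j(t_j+\cdot)$ and $U_j$ converge in $C^3_{loc}$ to the same map $R\om$.

Apply Lemma \ref{l:linear} with the normalizing factor $d_j(t_j)\geqslant m_j$. Since $\xi_j/m_j\to0$, the limit is $R(\zeta_0\times\om)$. It does not depend on $t$, and $|\zeta_0|=1$ by the normalization. In case (i) this contradicts \eqref{orth2} and \eqref{killing}. In case (ii) it contradicts $d_j(t_j')\leqslant e^{-1/2}d_j(t_j)$. The claim is proved.

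We may now apply Lemma \ref{l:linear} to $u_j(s_j+\cdot)$ and $U_j$ with the normalizing factor $N_j$. Along a subsequence, $R_j\to R$ and $\xi_j/N_j\to R\zeta$, and the limit is $R((t\zeta+\zeta_0)\times\om)$. By \eqref{orth2} and \eqref{killing}, $\zeta_0=0$. Hence the left hand side of \eqref{better} is $o(N_j)$, which is a contradiction.
\end{proof}

\begin{lemma}\label{l:drift}
If $\delta$ is small enough, then, under the hypotheses of Proposition \ref{p:better},
\begin{equation}\label{drift}
|\Lambda(s)-\xi(R(s))|\leqslant\tfrac12\big(|\xi(R(s))|+e^{s/2}\big)\qquad\text{for all }s\leqslant0.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{orth} gives
\[
\int_{S^2}u_t\times R\om\,dA+\int_{S^2}u\times(\Lambda\times R\om)\,dA=0.
\]
By \eqref{killing}, the second integral is $\frac{8\pi}3\Lambda+O(\delta|\Lambda|)$. By \eqref{better} and \eqref{killing}, the first is $-\frac{8\pi}3\xi+O\big((\eta+\delta)(|\xi|+e^{s/2})\big)$. It suffices to take $\eta$, and then $\delta$, small.
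\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:pf}

Fix $\delta$ as in Lemma \ref{l:drift}, and let $\ep\leqslant\delta$ be as in Proposition \ref{p:close} and small enough for Proposition \ref{p:F}. After a translation, a dilation and possibly a change of sign, $u$ satisfies the hypotheses of Proposition \ref{p:better}.

Write $R(t)=R_{e(t)}(\theta(t))$ with $\theta(t)\in[0,\pi]$. The function $\theta$ is Lipschitz, being the distance from $R(t)$ to the identity. Differentiating $\tr R=1+2\cos\theta$ shows that $\dot\theta=\Lambda\cdot e$ whenever $0<\theta<\pi$. Abbreviate $F=F(\theta(t),\ka)$. Since $\xi(R)=Fe$, the estimate \eqref{drift} implies
\begin{equation}\label{mono}
(\sgn F)\,\dot\theta\geqslant\tfrac12|F|-\tfrac12e^{t/2}\qquad\text{whenever }F\neq0.
\end{equation}

Let $\Sigma(\theta):=\int_0^\theta\sgn F(\theta',\ka)\,d\theta'$. By Proposition \ref{p:F}, the function $F(\cdot,\ka)$ either vanishes identically or has three zeros in $[0,\pi]$. In both cases the derivative of $\Sigma(\theta(t))$ vanishes at almost every $t$ at which $F=0$. Therefore
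\[
\frac{d}{dt}\Sigma(\theta(t))\geqslant\tfrac12|F|-\tfrac12e^{t/2}\qquad\text{for almost every }t\leqslant0.
\]
This is our substitute for the monotonicity formula. As the oscillation of $\Sigma$ on $[0,\pi]$ is at most $\pi$, integration gives
\[
\int_{-\infty}^0|\xi(R(t))|\,dt\leqslant2\pi+2.
\]

By \eqref{drift}, $\Lambda$ is integrable. Hence $R(t)$ converges to some $R_0\in SO(3)$ as $t\to-\infty$, and $\xi(R_0)=0$. Now \eqref{better} shows that
\[
\|u-U_{R_0}\|_{C^2(Z_s)}\to0\qquad\text{as }s\to-\infty.
\]
This is the asserted convergence in $C^2_{loc}(\R^3\setminus\{0\})$. Convergence in $W^{1,2}_{loc}$ follows from the bound $|\nabla u|\leqslant C/|x|$. The limit $U_{R_0}$ is homogeneous and axially symmetric by Lemma \ref{l:LS}, and it is a minimizer by (F2). \qed

\section{Which Defects Occur}\label{s:min}

We have shown that every tangent map is $\pm U_R$ for some $R$ with $\xi(R)=0$. We now prove the converse.

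\begin{proposition}\label{p:min}
If $|\ka|$ is small enough and $\xi(R)=0$, then $U_R$ is the only minimizer of $E_\ka$ in $B_1$ with its boundary values.
\end{proposition}

\begin{proof}
Otherwise there are $\ka_j\to0$, rotations $R_j\to R$ and solutions $U_j=U_{R_j}$ of $\cT_{\ka_j}(U_j)=0$, together with minimizers $u_j\neq U_j$ having the same boundary values. By Lemma \ref{l:one}, $u_j$ has a single singular point $p_j$, and $p_j\to0$. Put
\[
w_j:=u_j-U_j(\cdot-p_j),\qquad m_j:=\max_{x\in\overline{B_1}}|x-p_j|^{1/2}|w_j(x)|.
\]
Both $u_j$ and $U_j(\cdot-p_j)$ have zero force on the spheres in $B_1$ centred at $p_j$. On $\partial B_1$,
\begin{equation}\label{bdry}
w_j=U_j-U_j(\cdot-p_j)=R\,p_j^\top+o(|p_j|)\qquad\text{in }C^3(S^2).
\end{equation}
Hence $|p_j|\leqslant Cm_j$. In particular $m_j>0$, since otherwise $p_j=0$ and $u_j=U_j$. Let $m_j$ be attained at $x_j$, and put $r_j:=|x_j-p_j|$.

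Suppose first that $r_j\to0$ along a subsequence. We have
\begin{equation}\label{decay}
|w_j(p_j+r_jx)|\leqslant|x|^{-1/2}|w_j(x_j)|\leqslant2|x|^{-1/2}.
\end{equation}
By Proposition \ref{p:close}, a subsequence of $u_j(p_j+r_j\,\cdot)$ converges in $C^3_{loc}(\R^3\setminus\{0\})$ to a map $R'\om$. Letting $j\to\infty$ and then $|x|\to\infty$ in \eqref{decay} shows that $R'=R$. Lemma \ref{l:linear}, with the normalizing factor $|w_j(x_j)|$, now gives a nonzero limit which does not depend on $|x|$. By \eqref{decay} this limit is bounded by $|x|^{-1/2}$, which is impossible.

So $r_j$ is bounded below. We repeat the proof of Lemma \ref{l:linear}, using also the Schauder estimates at $\partial B_1$, which are available by Lemma \ref{l:one} and \eqref{bdry}. A subsequence of $w_j/m_j$ converges in $C^2_{loc}(\overline{B_1}\setminus\{0\})$ to a nonzero limit $Rw$. The field $w$ satisfies \eqref{jacobi} with $\zeta=0$ for $t\leqslant0$, and $|w|\leqslant e^{|t|/2}$. Its boundary value is $q^\top$, where $q=\lim p_j/m_j$. This contradicts Lemma \ref{l:jacobi}(b).
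\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
A nonconstant homogeneous minimizer is its own tangent map at the origin. By Section \ref{s:pf}, it equals $\pm U_R$ with $\xi(R)=0$. Conversely, by Proposition \ref{p:min} and scaling, each such map is a minimizer on $\R^3$.

Up to equivalence, $R=R_e(\theta)$ with $e$ fixed, $\theta\in[0,\pi]$ and $F(\theta,\ka)=0$. Different values of $\theta$ give inequivalent maps, because the angle of the optimal rotation is invariant under $\star$. If $\al\neq0$, Proposition \ref{p:F} leaves
\[
U_I=\om,\qquad U^h:=U_{R_e(\pi)},\qquad U^t:=U_{R_e(\theta_\ka)},
\]
and the estimate in (i) follows from Lemma \ref{l:LS}. If $\al=0$, the same proposition gives (ii).
\end{proof}

The sign of $F$ decides which of the three defects is seen.

\begin{proposition}\label{p:select}
Let $\theta_0\in(0,\pi)\setminus\{\theta_*\}$, and let $|\ka|$ be sufficiently small, depending on $\theta_0$. Then every minimizer in $B_1$ with boundary values $R_e(\theta_0)\om$ has exactly one singular point. Its tangent map is
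\begin{itemize}
\item twisted, if $k_1>k_2$;
\item radial, if $k_1<k_2$ and $\theta_0<\theta_*$;
\item hyperbolic, if $k_1<k_2$ and $\theta_0>\theta_*$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $4h$ be the distance from $\theta_0$ to $\{0,\theta_*,\pi\}$, and fix $t_0<0$ with $e^{t_0/2}<h$. By Lemma \ref{l:one}, for small $|\ka|$ there is exactly one singular point. Define $\theta(t)$ around it as in Section \ref{s:pf}, with a dilation factor independent of $\ka$. By Lemma \ref{l:one} again, we may assume that $|\theta(t_0)-\theta_0|<h$, and also that $|\theta_\ka-\theta_*|<h$. Then $\theta(t_0)$ is at distance more than $2h$ from the zeros of $F$.

Integrating \eqref{mono} shows the following. As $t$ decreases from $t_0$, the angle $\theta$ cannot cross an interval of length $h$, on which $F\ne0$, in the direction of $\sgn F$.

If $\al>0$, then $F<0$ on $(0,\theta_\ka)$ and $F>0$ on $(\theta_\ka,\pi)$. So $\theta$ stays away from $0$ and $\pi$, and its limit is $\theta_\ka$. If $\al<0$, the signs are reversed. Then $\theta$ stays away from $\theta_\ka$, and its limit is the endpoint of $[0,\pi]$ lying on the same side of $\theta_\ka$ as $\theta_0$.
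\end{proof}

\end{document}
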